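\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\girth}{girth}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Sch\"affer's conjecture}
\newtheorem{innertheorem}{Theorem}
\newenvironment{maintheorem}[1]
  {\renewcommand\theinnertheorem{#1}\innertheorem}{\endinnertheorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newenvironment{claim}{\par\smallskip\noindent\textbf{Claim.}\itshape}{\par}
\newenvironment{claimproof}{\par\smallskip$\rhd$}{$\lhd$\par\smallskip}
\numberwithin{equation}{section}

\title{The largest girth of a normed space}
\author{Claude}
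\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The girth of a normed space is the length of the shortest centrally symmetric closed curve on its unit sphere. Sch\"affer conjectured that in dimension at least three the girth is at most $2\pi$, and that only Euclidean spaces reach this value. We show that the conjecture is false in dimension three and true in every sufficiently large dimension, finite or infinite. The counterexample is a deformation of the round sphere that is almost Zoll to second order. The positive result is obtained by measuring the gap between the unit ball and its dual with the Aleksandrov--Fenchel inequality.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Go\l\k{a}b~\cite{Golab} says that \emph{the unit circle of a normed plane, measured with the norm itself, has length between $6$ and $8$}. The Euclidean value $2\pi$ is therefore not extremal in the plane. Sch\"affer~\cite{Schaffer67,Schaffer76} extended this invariant to all dimensions.

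\begin{definition*}
The \emph{girth} of a real normed space is the infimum of the lengths of the centrally symmetric closed curves on its unit sphere. Equivalently, it is twice the infimum of the intrinsic distances between antipodal points of that sphere.
\end{definition*}

The girth can only increase on passing to a subspace. Hence the largest girth in dimension $n$ is a non-increasing function of $n$, and by Dvoretzky's theorem it tends to $2\pi$. Sch\"affer asked whether this limit is reached already for $n=3$ (see~\cite{Schaffer67,Schaffer76} and the problem list~\cite{Problems}).

\begin{conjecture}
The girth of a normed space of dimension at least three is at most $2\pi$, with equality only if the space is Euclidean.
\end{conjecture}

We disprove both assertions in dimension three and prove both in high dimensions.

\begin{maintheorem}{I}
There are real-analytic norms on $\R^3$, arbitrarily $C^\infty$-close to the Euclidean norm on the unit sphere, whose girth is greater than $2\pi$. There are also non-Euclidean norms on $\R^3$ whose girth is exactly $2\pi$.
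\end{maintheorem}

\begin{maintheorem}{II}
There is an integer $n_0$ such that every real normed space of dimension at least $n_0$, finite or infinite, has girth at most $2\pi$. Equality holds if and only if the norm comes from an inner product.
\end{maintheorem}

Thus the largest girth does attain its limit in a finite dimension, but later than predicted. Theorem~II is deduced from a local statement, which requires no smoothness of the norm.

\begin{maintheorem}{III}
For every sufficiently large even $k$ there is $\delta>0$ such that every non-Euclidean $k$-dimensional normed space at Banach--Mazur distance less than $1+\delta$ from Euclidean space has girth less than $2\pi$.
\end{maintheorem}

We do not decide the dimensions $4\le n<n_0$, and we do not compute $n_0$ or the largest girth in dimension three.

To our knowledge, the conjecture had not been decided in any dimension. The closest earlier results are the following. \'Alvarez Paiva~\cite{Dual} proved another conjecture of Sch\"affer, that a space and its dual have the same girth; Faifman~\cite{Faifman} obtained versions of this for quotient metrics and Grassmannians. In dimension three, Ivanov's Finsler version of Pu's inequality~\cite{Ivanov} bounds the square of the girth by $\pi$ times the Holmes--Thompson area of the unit sphere. This does not yield $2\pi$, because the cube has area $48/\pi>4\pi$.

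Our proofs have parallels with two principles that \'Alvarez Paiva, Balacheff and Tzanev~\cite{ABT} applied to the geometry of numbers. The first, which rests on~\cite{AB}, is that a systolic problem should be attacked by deforming towards a Zoll metric, one whose geodesics are all closed and of the same length. For Theorem~I we find a deformation of the Euclidean norm that lengthens the perturbed great circles on average, and then redistribute the gain almost evenly among them. The redistribution uses corrugations in the manner of Nash~\cite{Nash}. A different conjecture on closed geodesics was disproved by a Zoll perturbation in~\cite{BCK}.

The second principle is that a convex body should be studied together with its dual. For Theorem~III we construct curves whose positions are governed by the unit ball and whose velocities are governed by its dual. The gap between the two bodies then shortens the curves. To make this gain dominant we pass to a random quotient, a device familiar from Milman's work~\cite{Milman}.

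\medskip\noindent\textbf{Plan of the paper.}
Section~\ref{prelims} collects the facts we need on girth, nearly Euclidean planes and spherical harmonics. Theorem~I is proved in Section~\ref{three}, which uses only \S\ref{notation} and \S\ref{girth}. Theorems~II and~III are proved in Section~\ref{high}.

\section{Background on girth and convex bodies}\label{prelims}

\subsection{Notation}\label{notation}

For a $2\pi$-periodic function $f$, scalar or vector valued, we write $\av{f}$ for its mean, $f_m$ for its Fourier component of frequency $m\ge0$, and
\[
\tilde f(\theta)=f(\theta+\pi/2).
\]
We call $f$ \emph{antiperiodic} if $f(\theta+\pi)=-f(\theta)$. Such a function has only odd frequencies, and it has exactly one antiperiodic primitive, namely $-\frac12\int_\theta^{\theta+\pi}f$. For odd $m$,
\begin{equation}\label{shift}
\tilde f_m=\frac{s_m}{m}\,f_m',\qquad\text{where } s_m=\sin(m\pi/2)=\pm1 .
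\end{equation}
A \emph{symmetric curve} is an antiperiodic Lipschitz curve. Its length is taken over $[0,2\pi]$.

An orthonormal pair $(u,v)$ in $\R^k$ spans a plane $\Pi$ and defines the great circle
\[
u_\theta=\cos\theta\,u+\sin\theta\,v,\qquad v_\theta=u_\theta'=u_{\theta+\pi/2}.
\]
The symbol $\E$ denotes the average with respect to the rotation-invariant probability measure on the vectors, pairs and subspaces involved. For a function on the Euclidean unit sphere, $\nabla$ is the spherical gradient and $\|\cdot\|$ is the $L^2$ norm for this measure. For a norm, $\nabla$ is the ordinary gradient.

\subsection{Girth}\label{girth}

Let $N$ be a norm on $\R^k$ and let $\varphi$ be the restriction of $\log N$ to the Euclidean unit sphere. If $\gamma$ is a curve on that sphere, then $\gamma/N(\gamma)$ has speed $|\gamma'|\,F(\gamma,\gamma'/|\gamma'|)$ for the norm $N$, where
\begin{equation}\label{metric}
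F(u,v)=\frac{N\big(v-\partial_v\varphi(u)\,u\big)}{N(u)} .
\end{equation}
This holds wherever $N$ is differentiable at $\gamma$.

The first assertion of the next lemma goes back to Sch\"affer, and the last one also follows from~\cite{Dual}. We include a proof.

\begin{lemma}\label{exterior}
The girth of a finite-dimensional space $(X,N)$ is the infimum of the lengths of the symmetric curves $z$ with $N(z)\ge1$. It depends continuously on $N$. It does not exceed the girth of any subspace or quotient of $X$ of dimension at least two.
\end{lemma}

\begin{proof}
Denote the infimum by $e(N)$; clearly $e(N)\le\girth(X)$. If $N\le N'\le cN$, then $e(N)/c\le e(N')\le c\,e(N)$, so $e$ is continuous. By the Arzel\`a--Ascoli theorem there is a minimizing curve. It meets the unit sphere, since otherwise it could be scaled down.

Suppose that $N$ is strictly convex. A maximal arc of the minimizer outside the closed unit ball is locally shortest, hence a straight segment. Its endpoints are on the unit sphere, so it lies in the ball, a contradiction. Thus the minimizer lies on the sphere. For a general $N$, apply this to $N+\varepsilon|\cdot|$ and take a limit of minimizers.

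The assertion on subspaces is clear. Given a symmetric curve on the unit sphere of a quotient, lift its velocity to a measurable antiperiodic function with values in $X$ and the same norm. The antiperiodic primitive $z$ of the lift projects to the given curve. So $N(z)\ge1$, and $z$ has the same length.
\end{proof}

\subsection{Nearly Euclidean planes}

From now on $c$ and $C$ denote positive absolute constants, which may change from line to line.

Let $N$ be a norm on the plane $\Pi$ and put $n(\theta)=N(u_\theta)$. Assume that $|\log n|\le\delta$ with $\delta$ small. Let $h(\theta)$ be the support function of the unit disc of $N$ in the direction $u_\theta$, and set
\[
\M(\theta)=\sup_{s\ne0}\frac{|n(\theta+s)-n(\theta)|}{|s|}.
\]
The Hardy--Littlewood maximal inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{maximal}
\av{\M^2}\le C\av{n'^2},\qquad |\log(\tilde n/n)|^2\le C\av{n'^2}.
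\end{equation}

\begin{lemma}\label{planar}
The following estimates hold.
\begin{enumerate}
\item For $1/4\le r\le2$ and $s\in\R$,
\[
N(rv_\theta+su_\theta)\le r\,\tilde n(\theta)+C\big(s^2+\tilde\M(\theta)^2\big).
\]
\item If $n_1$ comes from another norm on $\Pi$ and $1/2\le n_1\le n$, then $|n_1'|\le\M+2\sqrt{n-n_1}$ almost everywhere. In particular $|n'|\le C\sqrt\delta$.
\item As $\delta\to0$, both $\av{(\log n)'^2}$ and $\av{(\log h)'^2}$ are equal to
\[
(2+o(1))\av{\log n+\log h},
\]
uniformly in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $rv_\theta+su_\theta$ has Euclidean length at most $r+2s^2$ and makes an angle at most $4|s|$ with $v_\theta$. Its norm is therefore at most $r\tilde n+8|s|\tilde\M+4s^2$.

(2) Convexity means that $n_1+n_1''\ge0$ as a distribution, so $n_1''\ge-2$. Hence
\[
s\,n_1'(\theta)\le n_1(\theta+s)-n_1(\theta)+s^2\le|s|\M(\theta)+(n-n_1)(\theta)+s^2 .
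\]
Optimize over $s$. For the last assertion, compare $n$ with the constant $e^\delta$.

(3) Let $\rho=1/n\le h$. Computing the Euclidean perimeter and area of the unit disc in two ways gives
\[
\av{h}=\big\langle\sqrt{\rho^2+\rho'^2}\big\rangle,\qquad \av{h^2-h'^2}=\av{\rho^2}.
\]
Since $\rho'=O(\sqrt\delta)$, both $\av{\rho'^2}$ and $\av{h'^2}$ equal $(2+o(1))\av{h-\rho}$. Finally, $\log h-\log\rho=(1+o(1))(h-\rho)$ pointwise.
\end{proof}

\subsection{Normal derivatives along great circles}

Let $k=2d\ge6$ and let $\chi$ be an even function in the Sobolev space $H^1(S^{k-1})$. Denote by $a^\chi(\theta)$ the component of $\nabla\chi(u_\theta)$ orthogonal to $\Pi$. It is antiperiodic. For odd $m$ put
\[
A_m(\chi)=\E\av{|a^\chi_m|^2}.
\]
By symmetry, $\sum_mA_m(\chi)=\frac{k-2}{k-1}\|\nabla\chi\|^2$.

\begin{lemma}\label{harmonics}
Each $A_m$ is continuous along weakly convergent sequences in $H^1$. If $\chi$ is orthogonal to the spherical harmonics of degree two, then
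\[
\sum_{m\ge3}A_m(\chi)\ge\frac14\sum_{m\ge1}A_m(\chi).
\]
\end{lemma}

\begin{proof}
Write $\chi=\sum\chi^{(l)}$ as a sum of spherical harmonics of even degrees $l$. Let $P_l$ be the zonal polynomial of degree $l$, with $P_l(1)=1$. By Schur's lemma and the addition theorem, the average of $\chi(Rx)\chi(Ry)$ over $R\in O(k)$ is $\sum_l\|\chi^{(l)}\|^2P_l(x\cdot y)$. Differentiating in $x$ and in $y$ along each direction normal to $\Pi$, we get
\[
\sum_mA_m(\chi)\cos m\theta=\E\big[a^\chi(\theta)\cdot a^\chi(0)\big]=(k-2)\sum_l\|\chi^{(l)}\|^2P_l'(\cos\theta).
\]
Therefore
\[
A_m(\chi)=\frac{k-2}{k-1}\sum_{l\ge2}c_{l,m}\|\nabla\chi^{(l)}\|^2,
\]
where $c_{l,m}$ is the coefficient of $\cos m\theta$ in $P_l'(\cos\theta)/P_l'(1)$.

The polynomial $P_l'$ is a multiple of the Gegenbauer polynomial
\[
C^{d}_{l-1}(\cos\theta)=\sum_{j=0}^{l-1}\alpha_j\alpha_{l-1-j}\cos(l-1-2j)\theta,\qquad \alpha_j=\binom{d+j-1}{j}
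\]
(see~\cite[\S6.4, \S9.6]{AAR}). Each term of this sum is $O(l^{2d-2})$, while the value at $\theta=0$ is $\binom{2d+l-2}{l-1}$, which has order $l^{2d-1}$. So $c_{l,m}\to0$ as $l\to\infty$, which proves the first assertion. For $l=2p+2\ge4$,
\[
\frac{c_{l,3}}{c_{l,1}}=\frac{\alpha_{p-1}\alpha_{p+2}}{\alpha_p\alpha_{p+1}}=\frac{p}{p+2}\cdot\frac{d+p+1}{d+p-1}\ge\frac13 .
\]
Hence $A_3\ge A_1/3$ when $\chi^{(2)}=0$, which proves the second.
\end{proof}

\section{Results in dimension three}\label{three}

\subsection{The second variation of the girth}

Let $\varphi$ be a smooth even function on $S^2$. For small $\varepsilon$,
\[
N_\varepsilon(x)=|x|\,e^{\varepsilon\varphi(x/|x|)}
\]
is a norm whose square has positive-definite Hessian away from the origin. Given a unit vector $e$, take an orthonormal basis $(u,v)$ of $e^\perp$ and put
\[
f(\theta)=\varphi(u_\theta),\qquad a(\theta)=\partial_e\varphi(u_\theta).
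\]
Define
\begin{equation}\label{Q}
Q_\varphi(e)=\Big\langle\tfrac12(\tilde f-f)^2+\tfrac12f'^2+f'\tilde f'\Big\rangle-\sum_{m\text{ odd}}b_m\av{a_m^2},
\end{equation}
where
\[
b_m=\frac{m-s_m}{2(m+s_m)}.
\]
This does not depend on the basis. Note that $b_1=0$, $b_3=1$ and $b_m\to1/2$.

\begin{proposition}\label{second}
As $\varepsilon\to0$ with $\varphi$ fixed,
\[
\girth(\R^3,N_\varepsilon)\ge2\pi\big(1+\varepsilon^2\inf_eQ_\varphi(e)\big)-O(|\varepsilon|^3).
\]
\end{proposition}

\begin{proof}
Formula~\eqref{metric} defines a smooth Finsler metric $F_\varepsilon$ on $S^2$, and $F_0$ is the round metric. Its Taylor expansion is
\begin{align*}
F_\varepsilon(u,v)={}&1+\varepsilon\big(\varphi(v)-\varphi(u)\big)\\
&+\varepsilon^2\Big(\tfrac12\big(\varphi(v)-\varphi(u)\big)^2+\tfrac12\partial_v\varphi(u)^2-\partial_v\varphi(u)\,\partial_u\varphi(v)\Big)+O(|\varepsilon|^3).
\end{align*}
Along a great circle, $\partial_v\varphi(u)=f'$ and $\partial_u\varphi(v)=-\tilde f'$.

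A shortest symmetric curve covers a shortest non-contractible loop in the projective plane. It is thus a geodesic of $F_\varepsilon$, of length $2\pi+O(\varepsilon)$. The geodesic equation depends smoothly on $\varepsilon$, so this curve is $O(\varepsilon)$-close in $C^2$ to the great circle with the same initial direction. It can therefore be parametrized as
\[
\gamma(\theta)=\frac{u_\theta+\varepsilon w(\theta)e}{|u_\theta+\varepsilon w(\theta)e|},
\]
with $w$ antiperiodic and bounded in $C^1$ independently of $\varepsilon$.

Up to errors $O(\varepsilon^2)$, the position of $\gamma$ is $u_\theta+\varepsilon we$ and its unit tangent is $v_\theta+\varepsilon w'e$. Its round speed is $1+\frac12\varepsilon^2(w'^2-w^2)+O(\varepsilon^4)$. Since $\av{\tilde f-f}=0$, its length divided by $2\pi$ is
\[
1+\varepsilon^2\Big\langle\tfrac12(\tilde f-f)^2+\tfrac12f'^2+f'\tilde f'+\tfrac12(w'^2-w^2)+\tilde aw'-aw\Big\rangle+O(|\varepsilon|^3).
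\]
By~\eqref{shift}, the terms containing $w$ add up to
\[
\sum_{m\text{ odd}}\Big(\tfrac12(m^2-1)\av{w_m^2}-(1-ms_m)\av{a_mw_m}\Big).
\]
The term with $m=1$ vanishes. For $m\ge3$, completing the square bounds the $m$-th term from below by $-b_m\av{a_m^2}$.
\end{proof}

It remains to find $\varphi$ with $\inf Q_\varphi>0$. We begin by making the mean positive.

\begin{lemma}\label{quartic}
For $\varphi_0(x)=x_3^4$, the function $Q_{\varphi_0}$ is an even polynomial of degree $8$ whose mean over $S^2$ is $16/315$.
\end{lemma}

\begin{proof}
Let $t$ be the third coordinate of $e$ and $s=\sqrt{1-t^2}$. For a suitable basis, $f=s^4\cos^4\theta$ and $a=4ts^3\cos^3\theta$. The frequencies $0$ and $2$ contribute nothing to the first term of~\eqref{Q}, and the frequency $4$ contributes $24\av{f_4^2}$. Since $f_4=\frac18s^4\cos4\theta$ and $a_3=ts^3\cos3\theta$,
\[
Q_{\varphi_0}(e)=\tfrac3{16}(1-t^2)^4-\tfrac12t^2(1-t^2)^3 .
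\]
The variable $|t|$ is uniformly distributed on $[0,1]$, so the mean is
\[
\frac3{16}\cdot\frac{128}{315}-\frac12\cdot\frac{16}{315}=\frac{16}{315}.\qedhere
\]
\end{proof}

\subsection{Corrugations}

The function $Q_{\varphi_0}$ takes negative values. We correct this with ripples that lengthen some curves and shorten others. For a unit vector $p$, an integer $j\ge1$ and $\omega>0$, consider the even function
\[
\chi_\omega(x)=\omega^{-1}(p\cdot x)^j\cos\big(\omega\,p\cdot x-j\pi/2\big),
\]
and let
\[
q_j(t)=\frac{\av{\cos^{2j}\theta}}{4}\,(1-t^2)^j\Big(\frac{1-t^2}{2j+2}-t^2\Big).
\]

\begin{lemma}\label{ripple}
For every smooth even $\varphi$ and every $\lambda\in\R$,
\[
Q_{\varphi+\lambda\chi_\omega}(e)\longrightarrow Q_\varphi(e)+\lambda^2q_j(p\cdot e)\qquad(\omega\to\infty),
\]
uniformly in $e$.
\end{lemma}

\begin{proof}
By compactness it suffices to argue along a sequence with $\omega\to\infty$ on which the bases $(u,v,e)$ converge. Put $t=p\cdot e$ and $s=\sqrt{1-t^2}$, and choose the bases so that $p\cdot u_\theta=s\cos\theta$. With $S(\theta)=\sin(\omega s\cos\theta-j\pi/2)$, the functions $f$ and $a$ associated with $\chi_\omega$ satisfy, up to errors $O(1/\omega)$,
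\[
f=0,\qquad f'=s^{j+1}\cos^j\theta\,\sin\theta\;S,\qquad a=-t\,s^j\cos^j\theta\;S .
\]
If $s\to0$, these tend to zero uniformly and so does $q_j(t)$, and we are done.

Otherwise $\omega s\to\infty$. By the Riemann--Lebesgue lemma, $S\to0$, $S^2\to\frac12$ and $S\tilde S\to0$ weakly in $L^2$. For the last limit, note that $S\tilde S$ is a sum of two waves with phases $\omega s(\cos\theta\pm\sin\theta)$, up to constants.

Thus $f'$ and $a$ tend weakly to zero, and the cross term between $\varphi$ and $\chi_\omega$ in the quadratic form~\eqref{Q} disappears in the limit. Also $\av{f'\tilde f'}\to0$. Because $b_m\to\frac12$, we have $\sum b_m\av{a_m^2}=\frac12\av{a^2}+o(1)$. Hence
\[
Q_{\chi_\omega}(e)=\tfrac14s^{2j}\big\langle\cos^{2j}\theta\,(s^2\sin^2\theta-t^2)\big\rangle+o(1)=q_j(t)+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{cone}
Every even polynomial on $S^2$ of degree at most $8$ and mean zero is a finite linear combination, with positive coefficients, of functions $e\mapsto q_j(p\cdot e)$ with $j\in\{1,2,3\}$ and $p\in S^2$.
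\end{lemma}

\begin{proof}
These polynomials form the space $V=H_2\oplus H_4\oplus H_6\oplus H_8$, where $H_l$ consists of the spherical harmonics of degree $l$. Since $q_j$ is a multiple of the derivative of $t(1-t^2)^{j+1}$, it has mean zero. So the functions $q_j(p\cdot e)$ belong to $V$.

\begin{claim}
These functions span $V$.
\end{claim}

\begin{claimproof}
Their span is invariant under rotations, and the $H_l$ are irreducible and pairwise non-isomorphic. It is enough to check that the span has a non-zero projection on each summand. The polynomial $q_j$ has degree exactly $2j+2$, which takes care of $H_4$, $H_6$ and $H_8$. The polynomial $q_1$ is a combination of the Legendre polynomials of degrees $2$ and $4$ and vanishes at $t=1$. Its two coefficients are therefore opposite, which takes care of $H_2$.
\end{claimproof}

For each $j$, the average of $q_j(p\cdot e)$ over $p$ is the zero function. Hence a linear functional on $V$ that is non-negative on all our functions vanishes on all of them, and so is zero. The convex cone they generate lies in no closed half-space, and must be all of $V$.
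\end{proof}

\begin{maintheorem}{I}
There are real-analytic norms on $\R^3$, arbitrarily $C^\infty$-close to the Euclidean norm on the unit sphere, whose girth is greater than $2\pi$. There are also non-Euclidean norms on $\R^3$ whose girth is exactly $2\pi$.
\end{maintheorem}

\begin{proof}
By Lemmas~\ref{quartic} and~\ref{cone}, there is a finite sum such that
\[
Q_{\varphi_0}(e)+\sum_i\lambda_i^2\,q_{j_i}(p_i\cdot e)=\frac{16}{315}\qquad\text{for all }e .
\]
Add the corresponding corrugations to $\varphi_0$ one at a time, choosing each frequency large after the previous ones have been fixed. Lemma~\ref{ripple} yields a real-analytic even function $\varphi$ with $Q_\varphi\ge1/20$ everywhere. By Proposition~\ref{second}, the girth of $N_\varepsilon$ exceeds $2\pi$ for all small $\varepsilon\neq0$.

Fix such an $\varepsilon$. The norms $(1-s)N_\varepsilon+s\|\cdot\|_\infty$ with $0<s\le1$ are not smooth, hence not Euclidean. For $s=1$ the girth is at most $6$, because the cube has a central section that is a regular hexagon. By continuity, the girth equals $2\pi$ for some $s\in(0,1)$.
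\end{proof}

\section{Girth in high dimensions}\label{high}

Fix $d\ge3$ and $k=2d$. Throughout \S\S\ref{gap}--\ref{dual-curves} we make the following assumption:

\smallskip
\emph{There is a sequence of non-Euclidean norms $N$ on $\R^k$, all of girth at least $2\pi$, whose Banach--Mazur distances to Euclidean space tend to $1$.}
\smallskip

We shall show that $d$ is then bounded by an absolute constant. The index of the sequence is omitted, and the symbols $o$ and $O$ refer to limits along it with $d$ fixed. The constants $c$ and $C$ do not depend on $d$.

\subsection{The gap between a body and its dual}\label{gap}

Let $K$ be the unit ball of $N$ and let $h$ be its support function, that is, the dual norm. On $S^{k-1}$ put
\[
\varphi=\log N,\qquad \eta=\log h .
\]
After linear changes of coordinates, $\varphi\to0$ uniformly. The matrix $\int_Kx\otimes x\,dx$ then converges to a multiple of the identity. After further linear changes that tend to the identity, we may assume that it is such a multiple and that $\E\varphi=0$. Still $\varphi\to0$ and $\eta\to0$ uniformly.

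For a subspace $B$, let
\[
N_B(x)=\min_{b\in B}N(x+b),\qquad x\in B^\perp,
\]
be the quotient norm, and let $\varphi_B=\log N_B$ on the unit sphere of $B^\perp$. The dual of $N_B$ is the restriction of $h$ to $B^\perp$, and
\[
-\eta\le\varphi_B\le\varphi .
\]
For $0\le r\le k-1$, let $\mu_r=\E\varphi_B(u)$, where $B$ has dimension $r$ and $u\perp B$. These numbers decrease from $\mu_0=0$ to $\mu_{k-1}=-\E\eta$. Set
\[
t_r=\mu_r-\mu_{r+1}\ge0,\qquad G=\sum_{r=0}^{k-2}t_r=\E(\varphi+\eta),\qquad g=\sqrt G .
\]

Let $u,v\in B^\perp$ be orthonormal. The support function of the unit disc of $N_B|_\Pi$ takes the value $1/N_{B\oplus\R v}(u)$ at $u$. Averaging Lemma~\ref{planar}(3) therefore gives
\begin{equation}\label{energy}
\begin{aligned}
\E\big(\partial_v\varphi_B(u)\big)^2&=(2+o(1))\,t_r\qquad(\dim B=r\le k-2),\\
\E\big(\partial_v\eta(u)\big)^2&=(2+o(1))\,t_{k-2}.
\end{aligned}
\end{equation}
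In particular $G>0$, since $\varphi$ is not constant. Moreover $\varphi/g$ and $\eta/g$ are bounded in $H^1$. Passing to a subsequence, we may assume that
\[
t_r/G\to\tau_r,\qquad \varphi/g\to\psi\ \text{ weakly in $H^1$ and strongly in $L^2$}.
\]
The function $\varphi+\eta$ is non-negative, has mean $G$ and tends uniformly to zero, so $\E(\varphi+\eta)^2=o(G)$. Consequently
\begin{equation}\label{limits}
\eta/g\to-\psi\ \text{ weakly in }H^1,\qquad \E\big(\varphi_B(u)/g-\psi(u)\big)^2\to0
\end{equation}
for every dimension of $B$.

The limit $\psi$ is even and has mean zero. It is also orthogonal to every harmonic $\chi$ of degree two. Indeed, our normalization says that $\E[e^{-(k+2)\varphi}\chi]=0$, whence $\E[\varphi\chi]=O(\|\varphi\|^2)=O(G)$.

Two numbers will control the estimates:
\[
T=\tau_d,\qquad D=\tau_d+\tau_{d+1}+\dots+\tau_{k-2}.
\]
In a random quotient of dimension $d$, the number $T$ measures the oscillation of the norm along a great circle, and $D$ measures the gap between the norm and the reciprocal of its dual.

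\begin{proposition}\label{room}
We have $D>0$ and $D\ge(d-1)T/4$.
\end{proposition}

\begin{proof}
For $1\le j\le k$, let $V_j=\E N_B(u)^j$ with $\dim B=j-1$. The projection of the dual body $K^*$ to $B\oplus\R u$ is dual to the section of $K$ by this subspace, so its radial function at $u$ is $N_B(u)$. Thus $V_j$ is the mean volume of the $j$-dimensional projections of $K^*$, normalized to be $1$ for the Euclidean ball. By Kubota's formula and the Aleksandrov--Fenchel inequality (see~\cite{Schneider}),
\[
V_j^2\ge V_{j-1}V_{j+1}\qquad(2\le j\le k-1).
\]
Expanding $e^{j\varphi_B}$ and using~\eqref{limits}, we find
\[
\log V_j=j\mu_{j-1}+\tfrac12j^2\|\psi\|^2G+o(G).
\]
The concavity of $\log V_j$ gives $(j-1)\tau_{j-2}-(j+1)\tau_{j-1}+\|\psi\|^2\le0$. It follows that $(r+1)(r+2)\tau_r$ is non-decreasing in $r$.

Since $\sum\tau_r=1$, we get $\tau_{k-2}>0$, and so $D>0$. Also $\tau_r\ge\tau_d/4$ for each of the $d-1$ indices $d\le r\le2d-2$.
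\end{proof}

From now on $B$ has dimension $d$, we write $Y=B^\perp$, and $(u,v)$ is an orthonormal pair in $Y$. The functions $n$ and $\M$ are those of Lemma~\ref{planar} for the norm $N_B|_\Pi$. By~\eqref{maximal} and~\eqref{energy},
\begin{equation}\label{loss}
\E\big\langle n'^2+\M^2+\log^2(\tilde n/n)\big\rangle\le CTG+o(G).
\end{equation}
By Lemma~\ref{exterior}, every symmetric curve $z$ in $Y$ with $N_B(z)\ge1$ has $N_B$-length at least $2\pi$. We apply this to two families of curves.

\subsection{Curves adapted to the limit $\psi$}

\begin{proposition}\label{first}
We have $\|\nabla\psi\|^2\le CT$.
\end{proposition}

\begin{proof}
Let $\psi^L$ be the sum of the harmonic components of $\psi$ of degree at most $L$. For each triple $(B,u,v)$, let $a(\theta)$ be the projection of $\nabla\psi^L(u_\theta)$ to $Y\cap\Pi^\perp$. Let $\beta$ be the sum of $\tilde a$ and the antiperiodic primitive of $a$, and let $w$ be the antiperiodic primitive of $-\beta$. Integration by parts gives
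\begin{equation}\label{parts}
\av{\tilde a\cdot w'-a\cdot w}=-\av{|\beta|^2}.
\end{equation}
Put $J=\E\av{|\beta|^2}$.

\begin{claim}
$J\ge c\|\nabla\psi^L\|^2$.
\end{claim}

\begin{claimproof}
By~\eqref{shift}, $\av{|\beta_m|^2}=(s_m-1/m)^2\av{|a_m|^2}$, and the factor is at least $4/9$ for $m\ge3$. Given $\Pi$, the space $Y\cap\Pi^\perp$ is a uniformly distributed subspace of $\Pi^\perp$ of dimension $d-2$. Hence $\E\av{|a_m|^2}=\frac{d-2}{k-2}A_m(\psi^L)$. By Lemma~\ref{harmonics},
\[
J\ge\frac19\cdot\frac{d-2}{2d-1}\,\|\nabla\psi^L\|^2 .
\]
This proves the claim, as $d\ge3$.
\end{claimproof}

Consider the smooth symmetric curves
\[
\gamma=\frac{u_\theta+gw}{|u_\theta+gw|}
\]
on the Euclidean unit sphere of $Y$. The map
\[
(B,u,v)\longmapsto\big(B,\gamma(0),\gamma'(0)/|\gamma'(0)|\big)
\]
of the compact manifold of triples depends smoothly on $g$ and is the identity for $g=0$. It is thus a diffeomorphism for small $g$. Replacing $(u,v)$ by $(u_\theta,v_\theta)$ only shifts the parameter of $\gamma$. By a change of variables, there is a smooth density $p=1+gp_1+O(G)$ such that
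\begin{equation}\label{density}
\E\Big\langle\Psi\big(B,\gamma,\gamma'/|\gamma'|\big)\,|\gamma'|\Big\rangle=\E[\Psi p]
\end{equation}
for every integrable function $\Psi$ of triples. Here $L$ is fixed.

Taking $\Psi=1$ gives
\[
\E p=1+\tfrac12G\,\E\av{|w'|^2-|w|^2}+o(G)\le1+\tfrac12JG+o(G).
\]
Taking $\Psi=\chi(v)-\chi(u)$ with $\chi$ smooth, and differentiating at $g=0$, gives
\[
\E\big[(\chi(v)-\chi(u))p_1\big]=\E\big\langle\nabla\chi(v_\theta)\cdot w'-\nabla\chi(u_\theta)\cdot w\big\rangle .
\]
By density this holds for $\chi\in H^1$. The right-hand side is an $O(k)$-invariant bilinear form in $\chi$ and $\psi^L$, so harmonics of different degrees are orthogonal for it. Its value at $\chi=\psi$ is therefore its value at $\chi=\psi^L$, which is $-J$ by~\eqref{parts}.

Let $F$ be the metric~\eqref{metric} for $N_B$, and put $x=\varphi_B(v)-\varphi_B(u)$. By Lemma~\ref{planar}(1), for almost every triple,
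\[
F(u,v)\le1+x+C\big(x^2+n'(0)^2+\tilde\M(0)^2\big).
\]
Since $\E x=0$ and $\E|x|=O(g)$, it follows from~\eqref{limits} that
\[
\E[xp]=g\,\E[xp_1]+o(G)=-JG+o(G).
\]
By~\eqref{density}, the mean length of the curves $\gamma/N_B(\gamma)$ is $2\pi\,\E[Fp]$. Using $p\le2$ and~\eqref{loss}, we obtain
\[
1\le\E[Fp]\le1-\tfrac12JG+CTG+o(G).
\]
Hence $J\le CT$. Apply the claim and let $L\to\infty$.
\end{proof}

\subsection{Curves steered by the dual body}\label{dual-curves}

The preceding argument does not see oscillations of $N$ that disappear in the weak limit. To exploit those, we move the velocity of a great circle towards the point where the unit ball touches the supporting hyperplane orthogonal to that velocity.

\begin{proposition}\label{secondfamily}
We have $D\le CT+C\sqrt{dT}\,\|\nabla\psi\|$.
\end{proposition}

\begin{proof}
For almost every triple $(B,u,v)$, the norms $N_B$ and $h$ are differentiable at almost every point of the great circle. Fix such a triple. The gradient of $h|_Y$ lies on the unit sphere of $N_B$. Therefore the vector
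\[
\xi(\theta)=\frac{\nabla(h|_Y)(v_\theta)}{h(v_\theta)}=v_\theta-\ell(\theta)u_\theta+y(\theta)
\]
satisfies $N_B(\xi)=1/h(v_\theta)$. Here $\ell=\frac{d}{d\theta}\eta(v_\theta)$, and $y$ is the projection of $\nabla\eta(v_\theta)$ to $Y\cap\Pi^\perp$.

Let $w$ be the antiperiodic primitive of $y$ and put $W=\max|w|$. Let $a(\theta)$ now denote the projection of $\nabla N_B(u_\theta)$ to $Y\cap\Pi^\perp$. By Lemma~\ref{planar}(2), both $|a|$ and $W$ tend to zero uniformly along our sequence.

\begin{claim}
$\limsup\,\E\big[W\av{|a|}\big]/G\le C\sqrt{dT}\,\|\nabla\psi\|$.
\end{claim}

\begin{claimproof}
By symmetry and~\eqref{energy},
\[
\E\av{|a|^2}=(d-2)\,\E\av{n'^2}\le2dTG+o(G).
\]
On the other hand,
\[
W\le\sqrt2\sum_m\frac1m\av{|y_m|^2}^{1/2},\qquad\text{so}\qquad W^2\le C\sum_mm^{-1/2}\av{|y_m|^2}.
\]
As $y$ is a projection of $\tilde a^{\eta}$, we get $\E W^2/G\le C\sum m^{-1/2}A_m(\eta/g)$. The sums $\sum_mA_m(\eta/g)$ are bounded. By~\eqref{limits} and Lemma~\ref{harmonics}, $A_m(\eta/g)\to A_m(\psi)$ for each $m$. Since $m^{-1/2}\to0$, it follows that $\limsup\E W^2/G\le C\|\nabla\psi\|^2$. The Cauchy--Schwarz inequality completes the proof.
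\end{claimproof}

Consider the symmetric planar convex body
\[
K_1=\big\{x\in\Pi:\ N_B(x+\zeta)\le1\text{ for some }\zeta\in Y\cap\Pi^\perp\text{ with }|\zeta|\le W\big\}.
\]
Let $\rho(\theta)$ be its radial function and $n_1=1/\rho$. Then $n_1\le n$. Also, for a suitable $\zeta$, convexity gives $1\ge N_B(\rho u_\theta+\zeta)\ge\rho n-|a|W$. Thus $\rho\le(1+|a|W)/n$, and Lemma~\ref{planar}(2) yields
\begin{equation}\label{radial}
\rho\,\tilde n\le\tilde n/n+C|a|W,\qquad \rho'^2\le C\big(\M^2+|a|W\big).
\end{equation}

For a constant $0<\kappa\le1/4$, define the symmetric curve
\[
z=\rho\,u_\theta+\kappa w .
\]
We have $N_B(z)\ge1$, since otherwise $\rho u_\theta$ would be an interior point of $K_1$. Its velocity is
\[
z'=\big[(\rho-\kappa)v_\theta+(\rho'+\kappa\ell)u_\theta\big]+\kappa\,\xi .
\]
By the triangle inequality, Lemma~\ref{planar}(1) and~\eqref{radial},
\[
N_B(z')\le\frac{\tilde n}{n}-\kappa\Big(\tilde n-\frac1{h(v_\theta)}\Big)+C\big(\kappa^2\ell^2+\M^2+\tilde\M^2+|a|W\big),
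\]
where $C$ does not depend on $\kappa$.

We average this inequality over $\theta$ and over the triples. The function $\log(\tilde n/n)$ has mean zero, so $\E\av{\tilde n/n}\le1+CTG+o(G)$ by~\eqref{loss}. Since $\varphi_B+\eta\ge0$,
\[
\E\Big\langle\tilde n-\frac1{h(v_\theta)}\Big\rangle=(1+o(1))\,\E(\varphi_B+\eta)=DG+o(G).
\]
By~\eqref{energy}, $\E\av{\ell^2}\le2DG+o(G)$. Finally, $\av{N_B(z')}\ge1$ because $z$ has length at least $2\pi$. Together with~\eqref{loss} and the claim, this gives
\[
0\le-\kappa D+C\kappa^2D+CT+C\sqrt{dT}\,\|\nabla\psi\| .
\]
Choose the absolute constant $\kappa$ so that $C\kappa\le1/2$.
\end{proof}

\subsection{Proofs of Theorems II and III}

\begin{maintheorem}{III}
For every sufficiently large even $k$ there is $\delta>0$ such that every non-Euclidean $k$-dimensional normed space at Banach--Mazur distance less than $1+\delta$ from Euclidean space has girth less than $2\pi$.
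\end{maintheorem}

\begin{proof}
If no such $\delta$ exists for $k=2d$, the assumption at the start of this section holds. Propositions~\ref{first}, \ref{secondfamily} and~\ref{room} give
\[
0<D\le C\sqrt d\;T\le\frac{4C\sqrt d}{d-1}\,D .
\]
This is impossible when $d$ is larger than an absolute constant.
\end{proof}

We use Dvoretzky's theorem~\cite{Dvoretzky} in the following form: \emph{given $k$ and $\delta>0$, there is $n_0$ such that every normed space of dimension at least $n_0$ has a $k$-dimensional subspace at Banach--Mazur distance less than $1+\delta$ from Euclidean space}.

\begin{maintheorem}{II}
There is an integer $n_0$ such that every real normed space of dimension at least $n_0$, finite or infinite, has girth at most $2\pi$. Equality holds if and only if the norm comes from an inner product.
\end{maintheorem}

\begin{proof}
Fix $k$ and $\delta$ as in Theorem~III, and take $n_0$ from Dvoretzky's theorem. An inner product space has girth $2\pi$. Let $X$ be any other normed space of dimension at least $n_0$.

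The parallelogram law fails in $X$, so $X$ has a non-Euclidean subspace $E_1$ of dimension $k$. It also has a $k$-dimensional subspace $E_0$ at distance less than $1+\delta$ from Euclidean space. The Grassmannian of $k$-dimensional subspaces of $E_0+E_1$ is connected, and the distance to Euclidean space is a continuous function on it. This function takes a value less than $1+\delta$ and a value greater than $1$. Hence it takes a value in $(1,1+\delta)$ at some subspace $E$. By Theorem~III,
\[
\girth(X)\le\girth(E)<2\pi .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Dual} J.C. \'Alvarez Paiva, \emph{Dual spheres have the same girth}, Amer. J. Math. \textbf{128} (2006), 361--371.

\bibitem{Problems} J.C. \'Alvarez Paiva, \emph{Some problems on Finsler geometry}, Handbook of Differential Geometry, Vol.~II, Elsevier, 2006, 1--33.

\bibitem{AB} J.C. \'Alvarez Paiva and F. Balacheff, \emph{Contact geometry and isosystolic inequalities}, Geom. Funct. Anal. \textbf{24} (2014), 648--669.

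\bibitem{ABT} J.C. \'Alvarez Paiva, F. Balacheff and K. Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. \textbf{301} (2016), 934--972.

\bibitem{AAR} G.E. Andrews, R. Askey and R. Roy, \emph{Special Functions}, Cambridge University Press, 1999.

\bibitem{BCK} F. Balacheff, C. Croke and M. Katz, \emph{A Zoll counterexample to a geodesic length conjecture}, Geom. Funct. Anal. \textbf{19} (2009), 1--10.

\bibitem{Dvoretzky} A. Dvoretzky, \emph{Some results on convex bodies and Banach spaces}, Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 1961, 123--160.

\bibitem{Faifman} D. Faifman, \emph{An extension of Sch\"affer's dual girth conjecture to Grassmannians}, J. Differential Geom. \textbf{92} (2012), 201--220.

\bibitem{Golab} S. Go\l\k{a}b, \emph{Quelques probl\`emes m\'etriques de la g\'eom\'etrie de Minkowski}, Trav. Acad. Mines Cracovie \textbf{6} (1932), 1--79.

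\bibitem{Ivanov} S. Ivanov, \emph{Filling minimality of Finslerian $2$-discs}, Proc. Steklov Inst. Math. \textbf{273} (2011), 176--190.

\bibitem{Milman} V.D. Milman, \emph{Almost Euclidean quotient spaces of subspaces of a finite-dimensional normed space}, Proc. Amer. Math. Soc. \textbf{94} (1985), 445--449.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{Schaffer67} J.J. Sch\"affer, \emph{Inner diameter, perimeter, and girth of spheres}, Math. Ann. \textbf{173} (1967), 59--82.

\bibitem{Schaffer76} J.J. Sch\"affer, \emph{Geometry of Spheres in Normed Spaces}, Marcel Dekker, 1976.

\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: the Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
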